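\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Exact Phase Retrieval from Three Random Coded Diffraction Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

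\begin{document}
\maketitle

\begin{abstract}
In phase retrieval from coded diffraction patterns, a signal $x\in\C^n$ has to be reconstructed from the Fourier intensities of several randomly masked copies of it. A handful of masks is enough in simulations, but the known guarantees for efficient recovery use at least a constant times $\log n$ of them. We prove that three masks with independent uniform phases suffice. For every signal whose largest entry exceeds its root mean square by at most a polylogarithmic factor, an explicit algorithm converges to the signal, up to a global phase, with probability tending to one. It reaches relative error $\epsilon$ in $n\,\mathrm{polylog}(n)\log(1/\epsilon)$ operations. The number three cannot be lowered, since two patterns fail to determine almost every signal. The proof separates the data matrix into a low-rank signal part and a pure-noise part, and controls the latter through the orthogonality of characters, with no rotational invariance.
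\end{abstract}

\tableofcontents

\section{Introduction}

In phase retrieval from coded diffraction patterns, an unknown signal $x\in\C^n$ has to be reconstructed from the intensities
\[
y_\ell=|FD_\ell x|^2,\qquad \ell=1,\dots,L .
\]
Here $F$ is the discrete Fourier transform, the \emph{masks} $D_\ell$ are known random diagonal matrices, and the modulus is taken entrywise. The model describes imaging systems in which a plate is placed next to the specimen and a detector records the diffracted intensity \cite{CESV,CLS}. Multiplying $x$ by a unimodular scalar does not change the data, so recovery is always meant up to a global phase.

Every mask costs an exposure, and the basic question is how many are needed. Cand\`es, Li and Soltanolkotabi \cite{CLS} proved that the PhaseLift relaxation succeeds with $O(\log^4n)$ masks. Gross, Krahmer and Kueng \cite{GKK} lowered this to $O(\log^2n)$, and Huang and Li \cite{HL} recently reached $O(\log n)$. For nonconvex methods see \cite{CLS2,CJWX,HW}. Local convergence of alternating projections is known for very few oversampled patterns \cite{CFL}, but with no guarantee that the basin of attraction can be reached. A count of parameters, and simulations going back to \cite{CESV,CLS}, suggest that a constant number of masks should be enough. To our knowledge, no efficient algorithm has been proved to recover the signal from $o(\log n)$ independent random masks, even when the signal is Gaussian.

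Much more is understood when the stacked matrix $(FD_\ell)_\ell$ is replaced by a Haar-distributed matrix with orthogonal columns. In that model the spectral estimator has a Baik--Ben Arous--P\'ech\'e type transition, at best at two measurements per unknown \cite{Ma,DBMM}. Message passing is predicted to reach vanishing error from about $2.3$ measurements per unknown \cite{MLKZ}. Experiments in \cite{Ma,MLKZ} indicate that coded diffraction patterns behave in the same way. Dudeja and Bakhshizadeh \cite{DB} proved such universality for a bounded number of linearized iterations, with subsampled Hadamard matrices and a Gaussian signal. Other universality theorems for a bounded number of iterations appear in \cite{DLS,WZF}. Results of this type cannot by themselves give exact recovery, and they assume that an informative starting point is supplied.

In this paper we prove that three random phase masks suffice for exact recovery in nearly linear time. We share a signal-plus-noise viewpoint with the analysis of spectral group synchronization by Romanov and Gavish \cite{RG}. They split a data matrix into a low-rank signal and a pure-noise matrix made of Haar-distributed group elements. They then establish a bulk law, an edge bound and an isotropy property for it, using the orthogonality relations of the group where one would normally use rotational invariance. We prove statements of similar kinds for masks, which are Haar-distributed elements of a torus, and we use them twice: once to find a starting point, and once to show that the problem is well conditioned near the solution. Our noise matrix has only $O(n)$ random parameters and depends on the signal, so the cycle counting of \cite{RG} is replaced by integration by parts.

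\section{Notation and setup}\label{sec:setup}

\paragraph{Observations.}
Signals are indexed by a group $\Gr$ of order $n$, which is a product of a fixed number of cyclic groups. This covers images and volumes. We write its characters as $\chi_a(j)=\chi_j(a)$, with $a,j\in\Gr$, and let $F_{aj}=n^{-1/2}\chi_a(j)$. For $\ell=1,2,3$ put
\[
U_\ell=FD_\ell,\qquad z_\ell=U_\ell x,\qquad y_\ell=|z_\ell|^2 .
\]
There are $3n$ measurements, and no oversampling. The data reveal $\norm{x}$, so we normalize $\norm x^2=n$.

\paragraph{Mask model.}
We take $D_\ell=\diag(d_{\ell j})$ with $d_{\ell j}=e^{\mathrm i\theta_{\ell j}}$, where the $3n$ phases $\theta_{\ell j}$ are independent and uniform.

\paragraph{The recovery algorithm.}
Throughout, $Z$ and $G$ are independent standard complex Gaussians, and scalar functions act on vectors entrywise. There are three stages.

\emph{(1) Spectral stage.} Let
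\begin{equation}\label{eq:N}
N(y)=\tfrac32-\tfrac94e^{-y/2},\qquad T=-\frac1{1+N},\qquad M_\ell=U_\ell^*\diag(T(y_\ell))U_\ell .
\end{equation}
Compute a top eigenvector $\hat v$ of $M_1+M_2+M_3$ with $\norm{\hat v}^2=57n/14$. Set $\hat w_\ell=-M_\ell\hat v$ and $s=14/17$.

\emph{(2) Message passing.} With $I_0,I_1$ the modified Bessel functions, let
\[
\hat z_s(y,p)=\E\big[Z\,\big|\,|Z|^2=y,\ Z+G/\sqrt s=p\big]=\sqrt y\,\frac p{|p|}\,\frac{I_1(2s\sqrt y|p|)}{I_0(2s\sqrt y|p|)} .
\]
Let $e(s)$ be the mean squared error of this estimator of $Z$, and put
\begin{equation}\label{eq:eta}
\eta^{(s)}(y,p)=\frac{\hat z_s(y,p)-s\,e(s)\,p}{2\,(1-e(s)-s\,e(s))} .
\end{equation}
We multiply $\eta^{(s)}$ by a fixed smooth, compactly supported function of $(y,|p|^2)/\log^2n$ that equals one on $[0,1]^2$. For a large constant $A$, repeat the following as long as $s<(\log n)^A$:
\begin{equation}\label{eq:update}
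\hat w_\ell\leftarrow\sum_{m\ne\ell}U_m^*\eta^{(s)}(y_m,U_m\hat w_m)\quad(\text{all }\ell\text{ at once}),\qquad s\leftarrow2\Big(\frac1{e(s)}-1-s\Big).
\end{equation}
This is a form of orthogonal, or vector, approximate message passing \cite{MP,SRF}.

\emph{(3) Refinement.} Start from $\hat x=\hat w_1$. With $r_\ell=|U_\ell\hat x|^2-y_\ell$, repeat
\begin{equation}\label{eq:polyak}
\hat x\leftarrow\hat x-\frac{\Lc}{144n}\,\xi,\qquad \Lc=\sum_\ell\norm{r_\ell}_1,\qquad \xi=2\sum_\ell U_\ell^*\diag(\operatorname{sign}r_\ell)U_\ell\hat x .
\end{equation}
This is a subgradient method with a Polyak-type step, as used for phase retrieval in \cite{DDP}.

\paragraph{Reconstruction quality.}
The error is $\dist(\hat x,x)=\min_{|c|=1}\norm{c\hat x-x}$. Running times count real arithmetic operations and evaluations of the scalar functions above.

\paragraph{Contributions.}
We prove that this algorithm converges to $x$ under a single assumption.

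\begin{assumption}\label{as:flat}
The signal is deterministic, and $\norm x_\infty\le(\log n)^{C_0}$ for a fixed constant $C_0$.
\end{assumption}

The assumption holds for images of bounded dynamic range, for pure phase objects, and for all but a vanishing fraction of the sphere. Constants $c,C$ may change from line to line, and never depend on $n$ or $x$. We write $n^{-\infty}$ for a quantity that decays faster than any power of $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\infty}$.

\section{Main results}

\begin{theorem}[Exact recovery from three masks]\label{thm:main}
Under Assumption~\ref{as:flat} there are constants $A,C$ such that the following holds with probability $1-o(1)$, where the $o(1)$ does not depend on $x$. The iterates of the algorithm converge to $x$ up to a global phase. For every $\epsilon\in(0,1/2)$, they satisfy $\dist(\hat x,x)\le\epsilon\norm x$ after at most $n(\log n)^C\log(1/\epsilon)$ operations.
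\end{theorem}

The second stage runs for about $\log\log n$ rounds, so we need to follow message passing for a growing number of steps. Consider the auxiliary iteration
\begin{equation}\label{eq:iter}
w^0_\ell=x,\qquad u_\ell^t=U_\ell^*\eta_{t,\ell}(z_\ell,U_\ell w_\ell^t),\qquad w_\ell^{t+1}=\sum_{m\ne\ell}u_m^t .
\end{equation}
Its \emph{Gaussian recursion} starts from $\alpha_{0,\ell}=1$ and $\sigma_{0,\ell}=0$. With $V_{t,\ell}=\alpha_{t,\ell}Z+\sigma_{t,\ell}G$, it reads
\begin{gather*}
\rho_{t,\ell}=\E\,\overline Z\,\eta_{t,\ell}(Z,V_{t,\ell}),\qquad \beta_{t,\ell}^2=\E|\eta_{t,\ell}(Z,V_{t,\ell})|^2-|\rho_{t,\ell}|^2,\\
\alpha_{t+1,\ell}=\sum_{m\ne\ell}\rho_{t,m},\qquad\sigma_{t+1,\ell}^2=\sum_{m\ne\ell}\beta_{t,m}^2 .
\end{gather*}
We write $D$ for real differentials, and $\partial_z,\partial_p$ for Wirtinger derivatives.

\begin{theorem}[State evolution]\label{thm:se}
Let Assumption~\ref{as:flat} hold, fix $C_1$, and let $k\le2(\log n)^{1/10}$. Suppose that for all $t\le k$ and all $\ell$, the smooth function $\eta=\eta_{t,\ell}:\C^2\to\C$ satisfies:
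\begin{enumerate}
\item (equivariance) $\eta(cz,cp)=c\,\eta(z,p)$ whenever $|c|=1$;
\item (growth) $|D_p\eta|\le(\log n)^{C_1}$, and $|D^j\eta|\le(\log n)^{C_1}(1+|z|+|p|)$ for $0\le j\le4$;
\item (centering) $|\E\,\partial_p\eta(Z,V_{t,\ell})|\le n^{-1/2}$.
\end{enumerate}
Suppose also that $|\alpha_{t,\ell}|,\sigma_{t,\ell}\le C_1$. Then w.o.p., for all $t\le k$ and all $\ell,m$,
\[
\tfrac1nx^*u_\ell^t=\rho_{t,\ell}+O(n^{-1/3}),\qquad \tfrac1n(u_\ell^t)^*u_m^t=\overline{\rho_{t,\ell}}\,\rho_{t,m}+\mathbf 1_{\ell=m}\beta_{t,\ell}^2+O(n^{-1/3}).
\]
\end{theorem}

\begin{remark}
Phase masks require some restriction on the signal, since all coordinate vectors produce the same data. The results of \cite{CLS,GKK,HL} cover every fixed signal by using masks of random modulus. We do not claim that Assumption~\ref{as:flat} is the weakest possible. As in those results, the signal is fixed before the masks are drawn. We treat noiseless data only.
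\end{remark}

\begin{remark}
The assumption disappears if one more random phase layer, common to the three exposures, is placed in series with the masks, in the manner of the cascaded designs discussed in \cite{Hu}. The data are then $|FD_\ell FD_0x|^2$. For any $x$, Hoeffding's inequality gives $\norm{FD_0x}_\infty\le\log n$ w.o.p. Theorem~\ref{thm:main} therefore recovers an arbitrary fixed signal from these $3n$ intensities.
\end{remark}

\paragraph{Outline.}
Section~\ref{sec:lower} discusses lower bounds. Section~\ref{sec:proof} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:se}, an edge bound for a pure-noise matrix, and two propositions. Section~\ref{sec:rmt} proves the edge bound. Section~\ref{sec:add} contains the remaining proofs, including that of Theorem~\ref{thm:se}. The Appendix states the background results that we use.

\section{Lower bounds for the number of masks}\label{sec:lower}

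\paragraph{Two phase masks.}
Let $n\ge2$. For any two unitary matrices $U_1,U_2$, almost every $x$ shares its data with a signal that is not a multiple of $x$. This is known from quantum tomography (see \cite{FSC}), and the argument is short. Normalize the two patterns and drop one entry from each. This defines a real analytic map from $\C P^{n-1}$ to $\R^{2n-2}$, and the two spaces have the same dimension. If the Jacobian vanishes identically, the constant rank theorem shows that almost every point lies on a fiber of positive dimension. Otherwise almost every point is regular. A regular point cannot be alone in its fiber, because a map from a closed manifold to Euclidean space has degree zero modulo two. In this sense the number three in Theorem~\ref{thm:main} is optimal, regardless of running time.

\paragraph{Other masks.}
If the mask entries vanish with a fixed positive probability, then order $\log n$ masks are needed just to see every coordinate \cite{GKK}. Phase masks do not have this obstruction. In the other direction, a few specially designed, mutually dependent patterns determine a generic signal by interference \cite{CESV}. That construction does not apply to independent masks.

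\section{Proof of the main result}\label{sec:proof}

We identify $\C$ with $\R^2$ and write $\ip uv=\operatorname{Re}u^*v$. From now on operators are only assumed to be real-linear, and adjoints and traces are the real ones. We write $J$ for multiplication by $\mathrm i$.

We need a slightly larger class of matrices than \eqref{eq:N}. Let $\T(z)$ be the symmetric operator on $\C$ with eigenvalue $T_{\rm r}(|z|^2)$ on $\R z$ and eigenvalue $T_{\rm t}(|z|^2)$ on $\R Jz$. We assume that $\T$ is a fixed smooth function on $\C$, bounded together with all its derivatives. Put
\[
M_\ell=U_\ell^*\diag(\T(z_\ell))U_\ell,\qquad M=M_1+M_2+M_3 .
\]
The case $T_{\rm r}=T_{\rm t}=T$ is \eqref{eq:N}. Let $P$ be the orthogonal projection onto $(\C x)^\perp$. The \emph{pure-noise matrix} $M^\circ$ is $PMP$, viewed as an operator on $(\C x)^\perp$. The rest of $M$ has bounded rank. Functions of $M^\circ$ are extended by zero on $\C x$.

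Let $\mu$ be the average of the laws of $T_{\rm r}(|Z|^2)$ and $T_{\rm t}(|Z|^2)$, and let $t_+=\max\operatorname{supp}\mu$. For $\omega>t_+$ define
\[
g(\omega)=\int\frac{d\mu(t)}{\omega-t},\quad N_\omega(t)=\frac1{g(\omega)(\omega-t)}-1,\quad\kappa(\omega)=\int N_\omega^2\,d\mu,\quad\lambda(\omega)=3\omega-\frac2{g(\omega)} .
\]
Then $\int N_\omega\,d\mu=0$ and $\lambda'=1-2\kappa$. By Cauchy--Schwarz $1/g$ is concave, so $\lambda(\cdot)$ is convex. Set $\lambda_+=\inf_{\omega>t_+}\lambda(\omega)$. Every $\lambda>\lambda_+$ equals $\lambda(\omega)$ for a unique $\omega$ with $2\kappa(\omega)<1$. We call this $\omega$ the \emph{parameter} of $\lambda$. It depends continuously on $\lambda$.

\begin{theorem}[The pure-noise matrix has no outliers]\label{thm:edge}
Under Assumption~\ref{as:flat}, for every $\epsilon>0$, w.o.p.\ $\lambda_{\max}(M^\circ)\le\lambda_++\epsilon$.
\end{theorem}

We also use the following two facts, proved in Subsections~\ref{sub:scalar} and~\ref{sub:sharp}.

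\begin{proposition}\label{prop:scalar}
There is $c>0$ such that $e(s)\le(1-c)/(1+3s/2)$ for all $s\ge14/17$.
\end{proposition}

\begin{proposition}\label{prop:sharp}
Under Assumption~\ref{as:flat} there is $C_2>0$ such that, with probability $1-o(1)$, every $h$ with $\operatorname{Im}x^*h=0$ satisfies
\[
\sum_{\ell,a}\big|\ip{z_{\ell a}}{(U_\ell h)_a}\big|\ge\nu\norm h,\qquad\nu=\sqrt n\,(\log n)^{-C_2}.
\]
\end{proposition}

\subsection{The spectral stage}

We approximate the eigenvector by a run of \eqref{eq:iter}. The link between eigenvectors and linear message passing is taken from \cite{Ma}. The device of an artificial first phase that knows the signal is due to \cite{MV}.

Write $N=N(|Z|^2)$. Since $|Z|^2$ is exponential, direct integration gives
\[
\E N=0,\qquad\E|Z|^2N=\tfrac12,\qquad\E N^2=\tfrac9{32},\qquad\E|Z|^2N^2=\tfrac{33}{64}.
\]
The function $T$ of \eqref{eq:N} takes values in $[-4,-2/5]$. At $\omega=0$ we have $g=1$, $\kappa=9/32$ and $\lambda=-2$. Since $\lambda'(0)>0$, it follows that $\lambda_+<-2$. By Theorem~\ref{thm:edge} and interlacing, there is $c>0$ such that w.o.p.\ the complex Hermitian matrix $M$ has at most one eigenvalue above $-2-c$.

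Let $k_0=\lfloor(\log n)^{1/10}\rfloor$ and $\psi=\frac12+\frac4{\sqrt7}(N-\frac12)$. Run \eqref{eq:iter} with
\[
\eta_0=\psi(|z|^2)z,\qquad\eta_t=N(|z|^2)p\quad(1\le t\le k_0),
\]
the same for all $\ell$. We have $\rho_0=\frac12$ and $\beta_0^2=\frac{16}7\cdot\frac{17}{64}=\frac{17}{28}$. For $t\ge1$, if $\alpha_t=1$ then $\rho_t=\frac12$ and $\beta_t^2=\frac{17}{64}+\frac9{32}\sigma_t^2$. So the recursion is stationary:
\[
\alpha_t=1,\quad\sigma_t^2=\tfrac{17}{14},\quad\rho_t=\tfrac12,\quad\beta_t^2=\tfrac{17}{28}\qquad(t\ge1).
\]
By Theorem~\ref{thm:se}, the vector $v=\sum_\ell u_\ell^{k_0}$ satisfies $\norm v^2/n=\frac94+\frac{51}{28}+O(n^{-1/3})=\frac{57}{14}+O(n^{-1/3})$.

For $t\ge1$, the differences $u_\ell^t-u_\ell^{t-1}$ are the iterates of a second run of \eqref{eq:iter}, in which $\eta_1$ is replaced by $N(|z|^2)p-\psi(|z|^2)z$. In that run $\rho_t=0$ for $t\ge1$, and $\beta_{t+1}^2=\frac9{16}\beta_t^2$. Put $\delta=(3/4)^{k_0}$. Theorem~\ref{thm:se} gives $\norm{w_\ell^{k_0+1}-w_\ell^{k_0}}=O(\delta\sqrt n)$ w.o.p. Since $-1/T=1+N$,
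\[
-M_\ell^{-1}w_\ell^{k_0}=w_\ell^{k_0}+u_\ell^{k_0}=v+(w_\ell^{k_0}-w_\ell^{k_0+1}).
\]
Hence $\norm{w_\ell^{k_0+1}+M_\ell v}=O(\delta\sqrt n)$. Summing over $\ell$ gives $\norm{Mv+2v}=O(\delta\sqrt n)$. Together with the eigenvalue bound, this shows that the top eigenvalue of $M$ is $-2+o(1)$, that it is separated from the others, and that $\dist(\hat v,v)=O(\delta\sqrt n)$.

The later stages commute with a global phase, so we may choose the phase of $\hat v$. We conclude that w.o.p.
\begin{equation}\label{eq:init}
\norm{\hat w_\ell-w_\ell^{k_0+1}}=O(\delta\sqrt n).
\end{equation}
Because of the gap, $O(\log n)$ power iterations with $M+12I$ from a Gaussian vector give $\hat v$ to this accuracy, with probability $1-o(1)$.

\subsection{The message passing stage}

Ignore the cutoff for a moment. Let $V=Z+G/\sqrt s$, $\hat z=\hat z_s(|Z|^2,V)$, $e=e(s)$ and $q=1-e-se$. As $\hat z$ is a conditional expectation,
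\[
\E\,\overline Z\hat z=\E|\hat z|^2=1-e,\qquad\E\,\overline V\hat z=\E\,\overline VZ=1 .
\]
Thus $\E\,\overline G\hat z=e\sqrt s$, and Gaussian integration by parts gives $\E\,\partial_p\hat z_s=se$. So \eqref{eq:eta} is centered. Moreover $\E\,\overline Z(\hat z-seV)=q$ and $\E|\hat z-seV|^2=q^2+eq$, so $\rho=\frac12$ and $\beta^2=e/(4q)$. The Gaussian recursion therefore maps $(\alpha,\sigma^2)=(1,1/s)$ to $(1,1/s')$, where $s'=2q/e$ is the updated value in \eqref{eq:update}.

By Proposition~\ref{prop:scalar}, $s'\ge(1+3c)s$ and $q\ge7/38$. The stage thus ends after $O(\log\log n)$ rounds.

We have $\hat z_s(y,p)=2sy\,p\,b(4s^2y|p|^2)$, where
\[
b(r)=\frac{I_1(\sqrt r)}{\sqrt r\,I_0(\sqrt r)}=\sum_{i\ge1}\frac2{r+j_i^2}
\]
and $j_i$ are the positive zeros of the Bessel function of order zero. Each derivative of $b$ is bounded on $[0,\infty)$. After the cutoff, the derivatives of order at most four of $(z,p)\mapsto\eta^{(s)}(|z|^2,p)$ are therefore bounded by a power of $\log n$. The cutoff changes the Gaussian recursion and the centering by $n^{-\infty}$.

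Continue the first auxiliary run from time $k_0+1$ with these functions. By Theorem~\ref{thm:se}, its final iterate satisfies $\norm{w_1-x}^2\le2n(\log n)^{-A}$ w.o.p. The algorithm applies the same maps to $(\hat w_\ell)$, and each map is $(\log n)^C$-Lipschitz. The discrepancy \eqref{eq:init} grows by at most $\exp(C(\log\log n)^2)$, which is smaller than any fixed power of $1/\delta$. So at the end of the second stage, w.o.p.,
\begin{equation}\label{eq:warm}
\dist(\hat w_1,x)\le2\sqrt n\,(\log n)^{-A/2}.
\end{equation}

\subsection{The refinement stage}

Take $A=2C_2+2$, and work on the event of Proposition~\ref{prop:sharp}. Suppose that $\dist(\hat x,x)\le\nu/12$, which holds initially by \eqref{eq:warm}. Rotate $\hat x$ so that $h=\hat x-x$ realizes the distance. Then $\operatorname{Im}x^*h=0$.

The residuals are $r_{\ell a}=2\ip{z_{\ell a}}{(U_\ell h)_a}+|(U_\ell h)_a|^2$. Hence
\[
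\Lc\ge2\nu\norm h-3\norm h^2\ge\nu\norm h,\qquad
\ip\xi h=\sum_{\ell,a}\operatorname{sign}(r_{\ell a})\big(r_{\ell a}+|(U_\ell h)_a|^2\big)\ge\Lc-3\norm h^2\ge\tfrac34\Lc .
\]
Also $\norm\xi\le6\norm{\hat x}\le12\sqrt n$. Therefore
\[
\Big\lVert h-\frac{\Lc}{144n}\xi\Big\rVert^2\le\norm h^2-\frac{\Lc^2}{288n}\le\Big(1-\frac{(\log n)^{-2C_2}}{288}\Big)\norm h^2 .
\]
The distance thus contracts at every step of \eqref{eq:polyak}. Each step of each stage costs $O(n\log n)$ operations by the fast Fourier transform. This proves Theorem~\ref{thm:main}. \qed

\section{Spectrum of the pure-noise matrix: proof of Theorem~\ref{thm:edge}}\label{sec:rmt}

\subsection{Symmetry and concentration}\label{sub:calc}

An entry $W_{ij}$ of an operator on $\C^n$ is a real $2\times2$ block, and $|W_{ij}|$ is its norm. Let $E_j$ be the projection onto coordinate $j$, which we also call \emph{site} $j$. A \emph{symbol} is a family $t=(t_a)_{a\in\Gr}$ of $2\times2$ blocks that depend smoothly on the phases. It defines the operator $[t]_\ell=U_\ell^*\diag(t)U_\ell$, said to be of \emph{type} $\ell$. For a fixed mask $m$, write $\partial_j=\partial/\partial\theta_{mj}$. Then
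\begin{equation}\label{eq:der}
\partial_j[t]_\ell=\mathbf 1_{\ell=m}\big([t]_\ell JE_j-JE_j[t]_\ell\big)+\delta_j[t]_\ell,\qquad\delta_j[t]_\ell:=[\partial_jt]_\ell .
\end{equation}
We extend $\delta_j$ to products by the Leibniz rule.

\paragraph{Size of the error terms.}
We consider products and iterations of length $O(k)$, where $1\le k\le2(\log n)^{1/10}$. Let $K=(\log n)^{Ck^2}$, with $C$ large. For deterministic $a>0$, write $X\prec a$ if
\[
\norm X_{L^p}\le(Kp)^ra\quad\text{for all }p\ge2,\qquad\text{with an \emph{exponent} }r=O(k^2).
\]
We choose $C$ so large that $(2\log n)^r\le K$ for all exponents that occur. By H\"older's inequality, exponents add under products, up to $O(1)$. A sum of $K$ terms, or a maximum of $n^{O(1)}$ terms, raises the exponent by $O(1)$.

For a set $S$ of sites, let $\E_S$ be the conditional expectation given the phases of all masks at $S$. Let $\nabla_S$ be the Jacobian with respect to all the \emph{other} phases, measured in operator norm, and let $\nabla=\nabla_\emptyset$. By \eqref{eq:pisier} in the Appendix, for scalar $X$,
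\begin{equation}\label{eq:conc}
\norm{\nabla_SX}\prec a\quad\Longrightarrow\quad|X-\E_SX|\prec a ,
\end{equation}
again at a cost $O(1)$ in the exponent.

Finally let $\Lambda=(\log n)^{C'k^4}$, with $C'$ large. By Markov's inequality with $p=\log^2n$, the bound $X\prec a$ implies that $|X|\le\Lambda a$ w.o.p. The exceptional event contributes $n^{-\infty}$ to all the moments below. The restriction on $k$ ensures that
\[
\Lambda^{O(k^2)}=n^{o(1)} .
\]
When $k$ is bounded, $K$ and $\Lambda$ are powers of $\log n$.

\paragraph{Symmetry.}
For $|c|=1$ and $b\in\Gr$, the substitution $d_{mi}\mapsto c\chi_b(i)d_{mi}$, applied to one mask $m$, preserves the law of the phases. It multiplies $U_m$ by $c$ and shifts its rows by $b$. Call a random vector or operator \emph{invariant} if it is unchanged by all these substitutions. The operators $M_\ell$ are invariant. So is $U_\ell^*\eta(z_\ell,U_\ell w)$, if $w$ is invariant and $\eta$ is equivariant.

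Let $u$ be invariant, and let $S$ be empty or a single site. Then
\begin{equation}\label{eq:orth}
\E_S[d_{mi}u_i]=0\qquad(i\notin S).
\end{equation}
For $S=\emptyset$, take $c=-1$ and $b=0$. For $S=\{j\}$, take $c=\overline{\chi_b(j)}$. This fixes site $j$ and multiplies $d_{mi}u_i$ by $\chi_b(i-j)$, which averages to zero over $b$.

\begin{definition}
Let $S$ be empty or a single site. An invariant vector $u$ is \emph{$S$-regular} if
\[
n^{-1/2}\norm u,\quad\max_{i\notin S}|u_i|,\quad\max_m\norm{U_mu}_\infty,\quad\norm{\nabla_Su}\quad\text{are all}\prec1 .
\]
An invariant operator $[t]_\ell$ is an \emph{$S$-letter} if $\max_a|t_a|\prec1$ and $\norm{\nabla_St}\prec1$, with exponents $O(k)$. We omit $S$ when it is empty. A \emph{word} is a product of $O(k)$ letters. It is \emph{alternating} if neighboring letters have different types.
\end{definition}

For an $S$-regular $u$ we have $\norm{\nabla_S(U_mu)}\le\max_{i\notin S}|u_i|+\norm{\nabla_Su}\prec1$. The vectors $x$ and $Jx$ are regular, by Assumption~\ref{as:flat} and \eqref{eq:conc}, and $\norm{\nabla z_\ell}\le\norm x_\infty$. A letter is an $S$-letter for every $S$, and its adjoint is a letter.

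\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(a)] If $u=U_\ell^*q$ is invariant, $\norm q\prec\sqrt n$ and $\norm{\nabla_Sq}\prec1$, then $u$ is $S$-regular. The exponent increases by $O(1)$.
\item[(b)] An $S$-letter maps $S$-regular vectors to $S$-regular vectors, and the exponents add up to $O(1)$. If $W$ is a product of $O(k)$ $\{j\}$-letters, then
\[
\max_{i\ne j}|W_{ij}|,\quad\max_{m,a}|(U_mW)_{aj}|,\quad\norm{\nabla_{\{j\}}(WE_j)},\quad\max_m\norm{\nabla_{\{j\}}(U_mWE_j)}\quad\text{are all}\prec n^{-1/2}.
\]
\item[(c)] For a letter $B=[t]_\ell$, the block $\E t_a$ is a complex scalar $\bar t$ that does not depend on $a$. We call it the \emph{mean} of $B$. Moreover $\max_i|B_{ii}-\bar t|\prec n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Jacobian of $D_\ell u=F^*q$ is $\prec1$. By \eqref{eq:conc} and \eqref{eq:orth}, $|u_i|\prec1$ for $i\notin S$. Differentiating $u=D_\ell^*F^*q$ now gives $\norm{\nabla_Su}\prec1$, and hence $\norm{\nabla_S(U_mu)}\prec1$. By \eqref{eq:orth}, only the site in $S$ contributes to $\E_S(U_mu)_a$, so this mean is at most $n^{-1/2}\E_S\norm u\prec1$. Apply \eqref{eq:conc} once more.

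(b) For $q=\diag(t)U_\ell u$ we have $\norm{\nabla_Sq}\le\max_a|t_a|\,\norm{\nabla_S(U_\ell u)}+\norm{U_\ell u}_\infty\norm{\nabla_St}$, so (a) applies. For the second claim, start from a deterministic vector of norm $\sqrt n$ supported on site $j$. Such a vector is $\{j\}$-regular.

(c) Invariance means that the substitution in mask $\ell$ sends $t_a$ to $c\,t_{a+b}\,c^{-1}$. So $\E t_a$ is independent of $a$ and commutes with rotations. The block $d_{\ell i}B_{ii}\overline{d_{\ell i}}=\sum_a\overline{F_{ai}}\,t_aF_{ai}$ has mean $\bar t$ and gradient at most $n^{-1/2}\norm{\nabla t}$.
\end{proof}

A \emph{simple letter} is an operator $B=\varphi(M_\ell)$, where $\varphi$ is real and $t(z)=\varphi(\T(z))$ has $C^3$ norm at most $K$. It is a letter with exponent $O(1)$. By Lindeberg's replacement argument, its mean differs from $\int\varphi\,d\mu$ by $O(Kn^{-3/2}\sum_j|x_j|^3)=O(K^2n^{-1/2})$. We call it \emph{centered} if $\int\varphi\,d\mu=0$. Its symbol depends only on mask $\ell$, and for that mask
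\begin{equation}\label{eq:simple}
\partial_jt_a=Dt(z_{\ell a})\big[J(U_\ell)_{aj}x_j\big],\qquad\norm{\delta_jB}\le\norm t_{C^1}\,|x_j|/\sqrt n .
\end{equation}
This formula also shows that $\sqrt n\,\delta_jB$ is a $\{j\}$-letter with exponent $O(1)$.

\begin{lemma}\label{lem:diag}
Let $W$ be a nonempty alternating word.
\begin{enumerate}
\item[(a)] If the means of its letters are at most $\varepsilon$ in modulus, where $\varepsilon\ge n^{-1/2}$, then $\big(\frac1n\sum_i\E|W_{ii}|^2\big)^{1/2}\le\Lambda^{O(k)}\varepsilon$.
\item[(b)] If its letters are simple and centered, then $\max_i|W_{ii}|\prec n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the length. A single letter is covered by Lemma~\ref{lem:reg}(c). Otherwise write $W=XB$, where $B$ has type $m$ and the last factor of $X$ does not. We first derive an inequality for a general entry $(i,j)$, which will be needed again.

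For $h\notin\{i,j\}$, differentiate in $\theta_{mh}$. By \eqref{eq:der},
\[
\partial_h(X_{ih}JB_{hj})=X_{ih}B_{hj}+(\partial_hX)_{ih}JB_{hj}+X_{ih}J(\delta_hB)_{hj}.
\]
The left side has zero mean under $\E_{\{i,j\}}$. Also, $(\partial_hX)_{ih}$ is $(\delta_hX)_{ih}$ plus terms $\pm X'_{ih}JX''_{hh}$, where $X=X'X''$. Here $X''$ is nonempty, since the last factor of $X$ is not of type $m$. Summing over $h$ and using Cauchy--Schwarz gives
\begin{equation}\label{eq:dec}
|\E_{\{i,j\}}W_{ij}|\le C\,\E_{\{i,j\}}\Big[\norm X\max_h|B_{hj}|+\max_{h\ne j}|B_{hj}|\sum_{X=X'X''}\norm{X'}\Big(\sum_h|X''_{hh}|^2\Big)^{1/2}+|R_{ij}|\Big],
\end{equation}
where the sum is over nonempty $X''$, and
\[
R_{ij}=\sum_{h\notin\{i,j\}}\big[(\delta_hX)_{ih}JB_{hj}+X_{ih}J(\delta_hB)_{hj}\big].
\]
The matrix $R$ is a sum of two products of matrices whose diagonals have been removed. Hence its Hilbert--Schmidt norm satisfies
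\begin{equation}\label{eq:R}
\norm R_{\rm HS}^2\le C\norm B^2\sum_h\norm{(\delta_hX)E_h}^2+C\norm X^2\sum_h\norm{E_h\,\delta_hB}^2 .
\end{equation}
Now take $i=j$. By Lemma~\ref{lem:reg}(b), both $|W_{ii}-\E_{\{i\}}W_{ii}|$ and $\max_{h\ne i}|B_{hi}|$ are $\prec n^{-1/2}$.

(a) For a letter $[t]_\ell$ and a possibly empty word $Y$, Lemma~\ref{lem:reg}(b) gives
\[
\sum_h\norm{(\delta_h[t]_\ell)YE_h}^2\le\sum_{h,a}|\partial_ht_a|^2|(U_\ell Y)_{ah}|^2\le Cn\norm{\nabla t}^2\max_{a,h}|(U_\ell Y)_{ah}|^2\prec1 .
\]
So $\norm R_{\rm HS}\prec1$. Denote the quantity in (a) by $\mathrm d(W)$. By \eqref{eq:dec} and Jensen's inequality, $\mathrm d(W)\le\Lambda^{C}(\varepsilon+\sum_{X''}\mathrm d(X''))$. The words $X''$ are alternating and shorter, so the claim follows.

(b) For $h\ne i$, apply Lemma~\ref{lem:reg}(b) at site $h$, to products in which one factor is $\sqrt n\,\delta_h$ of a simple letter. This gives $|(\delta_hX)_{ih}|\prec1/n$ and, by taking adjoints, $|(\delta_hB)_{hi}|\prec1/n$. So $|R_{ii}|\prec n^{-1/2}$, and \eqref{eq:dec} closes the induction. Each of the $O(k)$ steps adds $O(k)$ to the exponent.
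\end{proof}

\subsection{The bulk}

Let $\tf_1,\tf_2,\tf_3$ be freely independent with law $\mu$ under a faithful trace $\tau$, and let $\mf=\tf_1+\tf_2+\tf_3$. The Appendix recalls that the spectrum of $\mf$ lies in $(-\infty,\lambda_+]$. It also recalls that if $\lambda>\lambda_+$ has parameter $\omega$, then
\begin{equation}\label{eq:subord}
\tau\big[(\lambda-\mf)^{-1}\,\big|\,\tf_\ell\big]=(\omega-\tf_\ell)^{-1}.
\end{equation}

Any product of $O(k)$ simple letters can be written as a scalar plus $e^{O(k)}$ alternating words in centered simple letters. To do so, repeatedly merge neighbors of equal type and subtract $\mu$-means. By the definition of freeness, the scalar is $\tau$ of the same product in the $\tf_\ell$. We call this the \emph{centered expansion}.

\begin{lemma}\label{lem:bulk}
Let $\psi$ be smooth on $\R$, and let $\varphi_1,\varphi_2$ be real analytic near the convex hull of $\operatorname{supp}\mu$. Then w.o.p.
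\[
\max_j\Big|\big(\varphi_1(M_\ell)\psi(M^\circ)\varphi_2(M_\ell)\big)_{jj}-\tau\big(\varphi_1(\tf_\ell)\psi(\mf)\varphi_2(\tf_\ell)\big)\Big|\le(\log n)^{-5}.
\]
The failure probability is uniform over families of functions with uniformly bounded derivatives of each order.
\end{lemma}

\begin{proof}
All the spectra lie in a fixed interval. By Jackson's theorem, $\psi$ is within $(\log n)^{-6}$ on that interval of a polynomial of degree $k=\lfloor(\log n)^{1/10}\rfloor$. Its coefficients are $e^{O(k)}$. It thus suffices to treat the powers $P(MP)^i$, $i\le k$, with error $\prec n^{-1/2}$.

Expand every $P$ as $I-xx^*/n$. A term that contains a factor $xx^*/n$ has entries $\prec1/n$, because words map $x$ and $Jx$ to regular vectors. For the remaining term, use the centered expansion and Lemma~\ref{lem:diag}(b).
\end{proof}

\subsection{The dependence on the signal}

The operators $\delta_jB$ record the dependence of the symbols on the masks. They are individually small, but their total effect is of order one. The next lemma shows that this effect is confined to the signal direction.

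In this subsection, words have bounded length and the $C^3$ norms of simple letters are bounded by constants. For a simple letter $B$ of type $\ell$, with derivatives taken in mask $\ell$, put
\[
Q_B(Y)=\sum_j(\delta_jB)\,Y\,E_j .
\]
By \eqref{eq:simple} and Cauchy--Schwarz, every operator $Y$ satisfies
\begin{equation}\label{eq:Qcrude}
\sum_j\norm{\delta_jB}^2\le C,\qquad\norm{Q_B(Y)}\le C\norm Y,\qquad\norm{Q_B(Y)}\le Cn^{-1/2}\norm x_\infty\norm Y_{\rm HS}.
\end{equation}

\begin{lemma}\label{lem:Q}
Let $Y$ be a possibly empty word in simple letters. Then w.o.p., for all $v\in\C^n$,
\[
\norm{Q_B(Y)v}\le Cn^{-1/2}|x^*v|+n^{-1/5}\norm v .
\]
\end{lemma}

\begin{proof}
Write $U=U_\ell$. By the centered expansion, it suffices to treat two cases: $Y=\varphi(M_\ell)$, and $Y=\varphi(M_\ell)Y_0$. Here $\varphi$ may be constant, and $Y_0$ is a nonempty alternating word in centered simple letters whose first type is not $\ell$.

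\emph{First case.} By \eqref{eq:simple}, $(UQ_B(Y)v)_a=\sum_j\mathsf b_a(U_{aj}x_j,U_{aj}v_j)$ for bounded real-bilinear maps $\mathsf b_a:\C^2\to\C$. So this entry is a bounded linear combination of
\[
\sum_j\overline{U_{aj}x_j}\,U_{aj}v_j=\frac{x^*v}n,\qquad\sum_jF_{aj}^2\,d_{\ell j}^2x_jv_j,
\]
and their conjugates. The matrix $(F_{aj}^2)=n^{-1/2}(F_{2a,j})$ has norm $O(n^{-1/2})$, because $a\mapsto2a$ has a kernel of bounded size. The claim follows.

\emph{Second case.} In \eqref{eq:simple}, split $F_{aj}$ and $d_{\ell j}x_j$ into real and imaginary parts. This writes $UQ_B(Y)$ as a bounded number of terms $\Delta H\Delta'$. Here $\Delta,\Delta'$ are block diagonal, $\norm\Delta\le C$, $\norm{\Delta'}\le\norm x_\infty$, and
\[
H_{aj}=n^{-1/2}\chi_{\pm j}(a)\,(UY_0)_{aj}.
\]
It suffices to prove that $\norm H\le n^{-1/4+o(1)}$ w.o.p. We have
\[
(H^*H)_{ij}=\tfrac1nW^{(\pm(j-i))}_{ij},\qquad W^{(b)}=Y_0^*\,[\chi_b]_\ell\,Y_0 .
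\]
Since $W^{(b)}_{ij}=\sum_a(UY_0)_{ai}^*\,\chi_b(a)\,(UY_0)_{aj}$, Lemma~\ref{lem:reg}(b) and \eqref{eq:conc} give $|W^{(b)}_{ij}-\E_{\{i,j\}}W^{(b)}_{ij}|\prec n^{-1/2}$.

The proofs of \eqref{eq:dec} and \eqref{eq:R} did not use invariance, and the last two factors of $W^{(b)}$ have different types. So both apply to $W^{(b)}$. We square \eqref{eq:dec}, take expectations, and sum over all $(i,j)$ with $b=\pm(j-i)$. Each $b$ occurs for $n$ pairs.

The first term is $\prec n^{-1/2}$ for each pair, so it contributes $n^{1+o(1)}$. For each $b$, \eqref{eq:R} and \eqref{eq:Qcrude} give $\norm R_{\rm HS}\le C$, so the last term contributes $O(n)$. The middle term contributes at most $n^{o(1)}\sum_{X''}\sum_{h,b}\E|X''_{hh}|^2$, up to $n^{-\infty}$.

If $X''$ does not contain $[\chi_b]_\ell$, then $\sum_b|X''_{hh}|^2\prec1$ by Lemma~\ref{lem:diag}(b). If $X''=Y_1[\chi_b]_\ell Y_2$, then Parseval's identity and Lemma~\ref{lem:reg}(b) give
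\[
\sum_b|X''_{hh}|^2\le Cn\sum_a|(Y_1U^*)_{ha}|^2|(UY_2)_{ah}|^2\prec1 .
\]
So the middle term also contributes $n^{1+o(1)}$. Altogether $\E\norm H^4\le\E\norm{H^*H}_{\rm HS}^2\le n^{-1+o(1)}$.

Finally, perturb the phases in a direction $\dot\theta$. By Lemma~\ref{lem:reg}(b) and \eqref{eq:der}, the derivative of column $j$ of $H$ is at most a factor $\prec1$ times $n^{-1}\norm{\dot\theta}+n^{-1/2}\sum_m|\dot\theta_{mj}|$. Summing squares over $j$ shows that $\norm H$ has gradient $\prec n^{-1/2}$. Now \eqref{eq:conc} completes the proof.
\end{proof}

We also need an isotropy property. It is proved in Subsection~\ref{sub:iso} from Theorem~\ref{thm:se}, whose proof uses only Subsection~\ref{sub:calc}.

\begin{lemma}[Isotropy]\label{lem:iso}
Let $I\subset(\lambda_+,\infty)$ be compact, let $\varphi$ be as in Lemma~\ref{lem:bulk}, and let $\varepsilon>0$. W.o.p., every unit eigenvector $v$ of $M^\circ$ with eigenvalue in $I$ satisfies $|x^*\varphi(M_\ell)v|\le\varepsilon\sqrt n$.
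\end{lemma}

\subsection{The edge}

We use an identity that expresses the invariance of Haar measure, in the manner of Pastur and Vasilchuk \cite{PV}. Its terms have zero total mean, and we show that each outlier would contribute a positive amount.

\paragraph{The test function.}
Fix smooth functions $\zeta,\zeta_0:\R\to[0,1]$ with the following properties. The function $\zeta$ vanishes below $\lambda_+$ and equals one above $\lambda_++\epsilon/4$. The function $\zeta_0$ vanishes below $\lambda_++\epsilon/2$ and equals one above $\lambda_++3\epsilon/4$. Let $\lambda_0\in[\lambda_++\epsilon,C]$, where $C$ bounds $\norm M$, and put
\[
f(\lambda)=\zeta_0(\lambda)\exp\big(-(\lambda-\lambda_0)^2\log^2n\big).
\]
We will show that $\E\tr f(M^\circ)=n^{-\infty}$, uniformly in $\lambda_0$. A union bound over a grid of spacing $1/\log n$ then proves Theorem~\ref{thm:edge}.

Let $f^{[1]}$ be the divided difference of $f$, and let $r(\lambda,t)=(1-\zeta(t))/(\lambda-t)$. This function is smooth for $\lambda\in\operatorname{supp}\zeta_0$. Since $f=f\zeta$,
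\begin{equation}\label{eq:split}
f^{[1]}(\lambda,\lambda')=f(\lambda)r(\lambda,\lambda')+f(\lambda')r(\lambda',\lambda)+\zeta(\lambda)\zeta(\lambda')f^{[1]}(\lambda,\lambda').
\end{equation}
For bounded $\lambda,\lambda'$ we also have
\begin{equation}\label{eq:dd}
|f^{[1]}(\lambda,\lambda')|\le C\log^2n\,\big(f(\lambda)+f(\lambda')\big)+n^{-\infty}.
\end{equation}
This is clear if $|\lambda-\lambda'|\ge1/\log^2n$. Otherwise use the mean value theorem: the exponential factor varies by at most a constant factor between the two points, and it is $n^{-\infty}$ wherever $\zeta_0\ne1$.

\paragraph{The identity.}
Let $\omega$ be the parameter of $\lambda_0$. Put $\varphi(t)=1/(\omega-t)$, $g=g(\omega)$, and $g_2=\int\varphi^2d\mu=g^2(1+\kappa(\omega))$. Fix $\ell$, differentiate in mask $\ell$, and write $B=M_\ell$ and $\Phi=\varphi(B)$. The random variable
\[
\Xi_\ell=\sum_j\partial_j\tr\big(JE_j\Phi f(M^\circ)\big)
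\]
has mean zero, and is bounded by a power of $n$.

Let $v,v'$ run over a real orthonormal eigenbasis of $M^\circ$, with eigenvalues $\lambda_v$. In this basis $\partial_jf(M^\circ)$ has entries $f^{[1]}(\lambda_v,\lambda_{v'})\ip v{(\partial_jB)v'}$. Put $Y_v=r(\lambda_v,M^\circ)$. By \eqref{eq:split},
\[
\Xi_\ell=\sum_vf(\lambda_v)\,\Theta_\ell(v)+\Xi'_\ell,
\]
where
\begin{align*}
\Theta_\ell(v)&=\sum_j\Big[\ip v{JE_j(\partial_j\Phi)v}+\ip v{(\partial_jB)Y_vJE_j\Phi v}+\ip v{JE_j\Phi Y_v(\partial_jB)v}\Big],\\
\Xi'_\ell&=\sum_{j,v,v'}\zeta(\lambda_v)\zeta(\lambda_{v'})f^{[1]}(\lambda_v,\lambda_{v'})\ip v{(\partial_jB)v'}\ip{v'}{JE_j\Phi v}.
\end{align*}

\paragraph{Pairs of outliers.}
Put $a_v(j)=|v_j|+|(Bv)_j|+|(\Phi v)_j|$, so that $\sum_ja_v(j)^2\le C$. Let $\gamma=(\log n)^{-5}$. Since $\zeta(\mf)=0$, Lemma~\ref{lem:bulk} gives, w.o.p., $\sum_v\zeta(\lambda_v)a_v(j)^2\le C\gamma$ for all $j$.

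By \eqref{eq:der}, the product of the two inner products in $\Xi'_\ell$ is at most
\[
2a_v(j)^2a_{v'}(j)^2+|\ip v{(\delta_jB)v'}|\,a_v(j)a_{v'}(j),
\]
which is symmetric in $v,v'$. Multiply it by $\zeta(\lambda_{v'})$ and sum over $v'$ and $j$. By Cauchy--Schwarz and \eqref{eq:Qcrude}, the result is at most $C\gamma+C\sqrt\gamma\sum_j\norm{\delta_jB}a_v(j)\le C\sqrt\gamma$. With \eqref{eq:dd} we obtain, w.o.p.,
\begin{equation}\label{eq:pairs}
|\Xi'_\ell|\le C(\log n)^{-1/2}\tr f(M^\circ)+n^{-\infty}.
\end{equation}

\paragraph{A single outlier.}
Eigenvalues with $|\lambda_v-\lambda_0|>(\log n)^{-1/3}$ have weight $f(\lambda_v)=n^{-\infty}$, so we consider only the others. Below, $\approx$ means that for every fixed $\varepsilon>0$, w.o.p., the two sides differ by at most $\varepsilon$ for all such $v$. Let $Y=r(\lambda_0,M^\circ)$, so that $\norm{Y_v-Y}=o(1)$.

Insert \eqref{eq:der} into $\Theta_\ell(v)$. The terms that contain $\delta_j$ add up to
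\[
-\ip{Q_\Phi(I)Jv}v+\ip v{Q_B(Y_v)J\Phi v}-\ip{Q_B(Y_v\Phi)Jv}v .
\]
By \eqref{eq:Qcrude}, we may replace $Y_v$ by a fixed polynomial in $M^\circ$, at an arbitrarily small cost. By the last bound in \eqref{eq:Qcrude}, we may then replace $M^\circ$ by $M$, since the change has bounded rank and norm. Now Lemma~\ref{lem:Q} applies. We have $x^*v=0$, and $n^{-1/2}x^*\Phi v\approx0$ by Lemma~\ref{lem:iso}. So these terms are $\approx0$. By compactness, finitely many polynomials and values of $\omega$ serve for all $\lambda_0$.

Each remaining term contains a block $JX_{jj}J$, where $X$ is one of $\Phi$, $Y_v$, $BY_v$, $\Phi Y_vB$ and $\Phi Y_v$. Note that $r(\lambda_0,\mf)=(\lambda_0-\mf)^{-1}$. By Lemma~\ref{lem:bulk} and \eqref{eq:subord}, these five blocks $X_{jj}$ are, uniformly in $j$, close to the real scalars
\[
g,\qquad g,\qquad\omega g-1,\qquad\omega g_2-g,\qquad g_2 .
\]
(For $\Phi$ itself, use Lemma~\ref{lem:reg}(c).) Using $J^2=-I$ and $\sum_jE_j=I$, the three parts of $\Theta_\ell(v)$ give
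\begin{align*}
\Theta_\ell(v)&\approx\big[-g+\ip v{\Phi v}\big]+\big[-g\ip v{B\Phi v}+(\omega g-1)\ip v{\Phi v}\big]+\big[g-\omega g_2+g_2\ip v{Bv}\big]\\
&=g-g_2\big(\omega-\ip v{M_\ell v}\big),
\end{align*}
because $(\omega-B)\Phi=I$. Since $\ip v{Mv}=\lambda_v\approx3\omega-2/g$,
\[
\sum_\ell\Theta_\ell(v)\approx3g-\frac{2g_2}g=g\,\big(1-2\kappa(\omega)\big).
\]
The right side is bounded below by a positive constant, uniformly in $\lambda_0$.

\paragraph{Finishing the proof.}
Together with \eqref{eq:pairs}, this shows that $\sum_\ell\Xi_\ell\ge c\tr f(M^\circ)-n^{-\infty}$ w.o.p. Both sides are bounded by a power of $n$, and the left side has mean zero. Hence $\E\tr f(M^\circ)=n^{-\infty}$. \qed

\section{Additional proofs}\label{sec:add}

\subsection{Proof of Theorem~\ref{thm:se}}

\paragraph{Regularity.}
Let $w$ be regular and $q=\eta(z_\ell,U_\ell w)$. The growth condition gives $\norm q\prec\sqrt n$ and
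\[
\norm{\nabla q}\le K^2\big(1+\norm{z_\ell}_\infty+\norm{U_\ell w}_\infty\big)+K\norm{\nabla(U_\ell w)} .
\]
These bounds are linear in the quantities controlled at the previous step. By Lemma~\ref{lem:reg}(a), each iteration adds $O(1)$ to the exponent. So all the $u_\ell^t$ and $w_\ell^t$ are regular with exponent $O(k)$.

Call $\phi:\C^2\to\C$ a \emph{test function} if it is equivariant and its derivatives of order at most two are bounded by $K^C(1+|z|+|p|)^2$. For $w=w_\ell^t$, the vector $u=U_\ell^*\phi(z_\ell,U_\ell w)$ is then regular. The differentials of $\phi$, evaluated at $(z_\ell,U_\ell w)$, define letters $[D_z\phi]_\ell$ and $[D_p\phi]_\ell$. Their means are
\[
\gamma_z=\E\,\partial_z\phi(\xi),\qquad\gamma_p=\E\,\partial_p\phi(\xi),\qquad\text{where }\xi=\big(z_{\ell0},(U_\ell w)_0\big).
\]
Differentiating in mask $\ell$ gives
\begin{equation}\label{eq:jac}
\partial_hu=-JE_hu+[D_z\phi]_\ell JE_hx+[D_p\phi]_\ell(JE_hw+\partial_hw),\qquad
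\partial_hu_m^t=[D_p\eta_{t,m}]_m\,\partial_hw_m^t\quad(m\ne\ell).
\end{equation}

\paragraph{The induction.}
We prove the following by induction on $t$, with $\varepsilon_0=n^{-1/2}$ and $\varepsilon_{t+1}=\Lambda^{O(k)}\varepsilon_t$.
\begin{enumerate}
\item[(i)] The expected Gram matrix of $(x,w_\ell^t)/\sqrt n$ is within $\varepsilon_t$ of the covariance of $(Z,V_{t,\ell})$.
\item[(ii)] The letters $[D_p\eta_{t',m}]_m$ with $t'<t$ have means at most $\varepsilon_t$ in modulus.
\end{enumerate}
Both are trivial at $t=0$. Assume that they hold at time $t$.

Iterate \eqref{eq:jac}, and split each $[D_z\eta]_\ell$ into its mean and a letter of mean zero. This writes $\partial_hw$ as a sum of $e^{O(k)}$ terms $WE_hc$, where $W$ and $c$ do not depend on $h$. Here $\norm c_\infty\prec1$, and $W$ is an alternating word whose letters have means at most $\varepsilon_t$. Since $w$ is either $x$ or a sum of messages from the other two masks, $W$ is nonempty and its first type is not $\ell$.

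Split $[D_p\phi]_\ell$ in the same way. Lemma~\ref{lem:diag}(a) then yields
\begin{equation}\label{eq:small}
\frac1n\sum_h\E\Big[|(\partial_hw)_h|^2+\big|([D_p\phi]_\ell\,\partial_hw)_h\big|^2\Big]\le\Lambda^{O(k)}\varepsilon_t^2 .
\end{equation}
Let $w'$ be $x$ or $w$. By \eqref{eq:jac}, the identity $\E\,\partial_h\ip{u_h}{Jw'_h}=0$ reads
\[
\E\ip{u_h}{w'_h}=\E\big\langle([D_z\phi]_\ell)_{hh}Jx_h+([D_p\phi]_\ell)_{hh}Jw_h+([D_p\phi]_\ell\partial_hw)_h,\ Jw'_h\big\rangle+\E\ip{u_h}{J(\partial_hw')_h}.
\]
Average over $h$, and use \eqref{eq:small} and Lemma~\ref{lem:reg}(c). Repeating this with $Jw'$ in place of $w'$, we obtain
\begin{equation}\label{eq:stein}
\tfrac1n\E\,u^*w'=\tfrac1n\E\,(\gamma_zx+\gamma_pw)^*w'+O(\Lambda^{O(k)}\varepsilon_t).
\end{equation}

\paragraph{Comparison with the Gaussian law.}
By symmetry, the pairs $(z_{\ell a},(U_\ell w)_a)$ all have the law of $\xi$. By Parseval's identity, the expected Gram matrix in (i) is the covariance of $\xi=(\xi_1,\xi_2)$, and \eqref{eq:stein} becomes
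\begin{equation}\label{eq:stein2}
\E\,\overline{\phi(\xi)}\,\xi_i=\E\,\overline{(\gamma_z\xi_1+\gamma_p\xi_2)}\,\xi_i+O(\Lambda^{O(k)}\varepsilon_t),\qquad i=1,2 .
\end{equation}
An independent Gaussian pair $\xi'=(Z,V_{t,\ell})$ satisfies the analogous identity exactly.

Let $H:\C^2\to\R$ be invariant under a common rotation of its arguments, with derivatives of order at most three bounded by $K^C(1+|z|+|p|)^2$. Put $\xi_\vartheta=\sqrt\vartheta\,\xi+\sqrt{1-\vartheta}\,\xi'$. Then
\[
\frac d{d\vartheta}\E H(\xi_\vartheta)=\frac12\sum_{i=1}^2\E\Big[\frac{\ip{\operatorname{grad}_iH(\xi_\vartheta)}{\xi_i}}{\sqrt\vartheta}-\frac{\ip{\operatorname{grad}_iH(\xi_\vartheta)}{\xi'_i}}{\sqrt{1-\vartheta}}\Big].
\]
Apply \eqref{eq:stein2} to the first term, with the test function $\phi(\xi)=\E_{\xi'}\operatorname{grad}_iH(\xi_\vartheta)$. Apply the exact identity to the second. The main terms involve the same expected second derivatives of $H$, multiplied by the two covariances, so they cancel up to the error in (i). Integrating $\vartheta^{-1/2}$ over $[0,1]$ gives
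\[
|\E H(\xi)-\E H(\xi')|\le\Lambda^{O(k)}\varepsilon_t .
\]
Take for $H$ the real and imaginary parts of $\partial_p\eta_{t,\ell}$, $\overline z\,\eta_{t,\ell}$ and $|\eta_{t,\ell}|^2$. This gives (ii) at time $t+1$. It also shows that $\frac1n\E\,x^*u_\ell^t$ and $\frac1n\E\norm{u_\ell^t}^2$ have the values claimed in the theorem, up to $\Lambda^{O(k)}\varepsilon_t$.

Now that (ii) is known at time $t+1$, the bound on $(\partial_hw')_h$ also holds for $w'=u_m^t$ with $m\ne\ell$. So \eqref{eq:stein} holds for this $w'$ too. Use it with $\phi=\eta_{t,\ell}$. Up to $\Lambda^{O(k)}\varepsilon_t$ we have $\gamma_p=0$, and the case $w'=x$ gives $\gamma_z=\rho_{t,\ell}$. Hence $\frac1n\E(u_\ell^t)^*u_m^t=\overline{\rho_{t,\ell}}\rho_{t,m}$ to the same accuracy. This gives (i) at time $t+1$.

Finally, $\varepsilon_{k+1}=n^{-1/2+o(1)}$. The normalized inner products have gradients $\prec n^{-1/2}$ by regularity, so \eqref{eq:conc} completes the proof. \qed

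\subsection{Verifying the isotropy condition: proof of Lemma~\ref{lem:iso}}\label{sub:iso}

Let $x'$ be $x$ or $Jx$, and correspondingly let $T'$ be $T_{\rm r}(|Z|^2)$ or $T_{\rm t}(|Z|^2)$. It suffices to bound $\ip v{\varphi(M_\ell)x'}$. Fix $\lambda\in I$, with parameter $\omega$, and put $g=g(\omega)$. Let $\psi(t)=(\varphi(t)-c)/(\omega-t)$, with $c\in\R$ chosen so that $\E|Z|^2\psi(T')=0$. Consider
\[
u_m^0=\mathbf 1_{m=\ell}\,\psi(M_\ell)x',\qquad u_m^{t+1}=N_\omega(M_m)\sum_{m'\ne m}u_{m'}^t .
\]
This has the form \eqref{eq:iter}, and it is centered because $\int N_\omega\,d\mu=0$. In its Gaussian recursion every $\rho_{t,m}$ vanishes, and $\sum_m\beta_{t,m}^2$ is multiplied by $2\kappa(\omega)<1$ at each step.

Fix $k$, and put $h_m=\sum_{t\le k}u_m^t$ and $h=\sum_mh_m$. By Theorem~\ref{thm:se}, w.o.p.
\[
\norm h\le C\sqrt n,\qquad|x^*h|=o(n),\qquad\norm{u_m^{k+1}}\le C\vartheta^k\sqrt n ,
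\]
where $C$ and $\vartheta<1$ do not depend on $k$ or on $\lambda\in I$. Summing the recursion gives $(I+N_\omega(M_m))(h-h_m)=h-u_m^0+u_m^{k+1}$, that is,
\[
h-h_m=g\,(\omega-M_m)(h-u_m^0+u_m^{k+1}).
\]
Sum over $m$ and divide by $g$. This gives $(\lambda-M)h=(\varphi(M_\ell)-c)x'$, up to an error of norm $C\vartheta^k\sqrt n$.

Now take the inner product with a unit eigenvector $v$ of $M^\circ$. Since $v\perp\C x$ and $\norm{h-Ph}=o(\sqrt n)$,
\[
n^{-1/2}|\ip v{\varphi(M_\ell)x'}|\le C|\lambda-\lambda_v|+C\vartheta^k+o(1).
\]
Choose $k$ large, and let $\lambda$ run over a fine finite net of $I$. \qed

\subsection{Proof of Proposition~\ref{prop:scalar}}\label{sub:scalar}

Let $V=Z+G/\sqrt s$. The best multiple of $|Z|V/|V|$ estimates $Z$ with error $1-\varrho^2$, where $\varrho=\E[\overline Z|Z|V/|V|]$. So $e(s)\le1-\varrho^2$. Writing $|V|^{-1}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{-t|V|^2}dt$ gives the classical formula
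\[
\E\big[V/|V|\,\big|\,Z\big]=\tfrac12\sqrt{\pi s}\;Z\;{}_1F_1(\tfrac12;2;-s|Z|^2).
\]
Integrate over the exponential variable $|Z|^2$, and apply Pfaff's transformation. With $q=s/(1+s)$,
\[
\varrho=\frac{3\pi}8\sqrt s\;{}_2F_1(\tfrac12,\tfrac52;2;-s)=\frac{3\pi}8\sqrt q\;\Psi(q),\qquad\Psi(q)={}_2F_1(\tfrac12,-\tfrac12;2;q)=1-\frac q8-\frac{q^2}{64}-\cdots .
\]
All the coefficients after the first are negative, and $\Psi(1)=8/(3\pi)$ by Gauss's formula. So $\Psi$ is positive and concave on $[0,1]$. It follows that
\[
H(q)=\frac23\Big(\frac{3\pi}8\Big)^2\Psi(q)^2\Big(1+\frac q2\Big)
\]
is log-concave, with $H(1)=1$. The value $s=14/17$ corresponds to $q_0=14/31$, and
\[
\Psi(q_0)\ge1-\frac{q_0}8-\frac{q_0^2}{64}-\Big(\frac{55}{64}-\frac8{3\pi}\Big)q_0^3>0.9393 .
\]
This gives $H(q_0)>1.0005$. By log-concavity, $H(q)\ge1+c(1-q)$ on $[q_0,1]$. Therefore
\[
e(s)\le1-H(q)\frac{3q/2}{1+q/2}\le\Big(1-\frac{3cq_0}2\Big)\frac{1-q}{1+q/2}.
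\]
The last fraction equals $1/(1+3s/2)$. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{sub:sharp}

We first obtain a lower bound in $\ell_2$ from Theorem~\ref{thm:edge}. We then pass to $\ell_1$ by showing that the linearized measurements cannot concentrate on few coordinates. All words here have bounded length, so $\prec$ hides only powers of $\log n$.

\paragraph{The bound in $\ell_2$.}
Define $\Ac:\C^n\to\R^{3n}$ by
\[
(\Ac h)_{\ell a}=\ip{\tilde z_{\ell a}}{(U_\ell h)_a},\qquad\tilde z=z/\sqrt{1+|z|^2}.
\]
Then $-\Ac^*\Ac$ is the matrix $M$ for $\T(z)=-\tilde z\ip{\tilde z}{\cdot}$, that is, for $T_{\rm r}(y)=-y/(1+y)$ and $T_{\rm t}=0$. The measure $\mu$ has support $[-1,0]$ and an atom of mass $1/2$ at zero. As $\omega\downarrow0$ we get $\omega g(\omega)\to1/2$, so $\lambda(\omega)/\omega\to-1$. Hence $\lambda_+<0$. By Theorem~\ref{thm:edge}, w.o.p.\ $\norm{\Ac h}\ge c\norm h$ on $(\C x)^\perp$.

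For every $h$ we also have $|\ip xh|=|\ip{z_1}{U_1h}|\le\sqrt{2n}\norm{\Ac h}$, and $\norm\Ac\le\sqrt3$. After decreasing $c$, it follows that
\begin{equation}\label{eq:l2}
\norm{\Ac h}\ge c\norm h\qquad\text{whenever }\operatorname{Im}x^*h=0 .
\end{equation}
Since $\Ac Jx=0$, the nonzero spectrum of $M$ lies in an interval $[-3,-c_1]$ with $c_1>0$. We take $c_1$ so small that this interval also contains the spectrum of $\mf$.

\paragraph{Words restricted to sparse vectors.}
For $n_0\ge1$, let $\norm X_{(n_0)}$ be the supremum of $\ip b{Xb'}$ over unit vectors $b,b'$ with at most $n_0$ nonzero coordinates each.

\begin{lemma}\label{lem:sparse}
Let $X=U_\ell YU_m^*$, where $Y$ is a fixed alternating word in centered simple letters. Assume that the first type of $Y$ is not $\ell$ and its last type is not $m$, or that $Y$ is empty and $\ell\ne m$. Then $\max_{a,b}|X_{ab}|\prec n^{-1/2}$, and $\E\norm X_{(n_0)}\le(\log n)^C\sqrt{n_0/n}$.
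\end{lemma}

\begin{proof}
If $\ell\ne m$, the substitution $D_\ell\mapsto-D_\ell$ shows that $\E X=0$. If $\ell=m$, then $\E[D_\ell YD_\ell^*]$ is block diagonal by \eqref{eq:orth}, so $\norm{\E X}\prec n^{-1/2}$ by Lemma~\ref{lem:diag}(b).

By \eqref{eq:der}, the derivative of $X$ in a direction $\dot\theta$ is a bounded number of terms of the two forms
\[
\pm(U_\ell Y')\diag(J\dot\theta_{q\cdot})(Y''U_m^*),\qquad(U_\ell Y'U_q^*)\diag(\nabla t\cdot\dot\theta)(U_qY''U_m^*).
\]
In the first $Y=Y'Y''$, and in the second $Y=Y'[t]_qY''$. Each term is thus $X'\diag(\Gamma\dot\theta)X''$, where $\Gamma$ is a linear map with $\norm\Gamma\prec1$. The factors $X',X''$ have bounded norm, and their entries are $\prec n^{-1/2}$. For the first form this is Lemma~\ref{lem:reg}(b). For the second it follows by induction on the length of $Y$. So each entry of $X$ has gradient $\prec n^{-1/2}$, and \eqref{eq:conc} gives the first claim.

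For the second claim, apply \eqref{eq:pisier} to the norm $\norm\cdot_{(n_0)}$, so that $\dot\theta$ is now standard Gaussian. Condition on the phases. By comparison of covariances, we may replace $\Gamma\dot\theta$ by $\norm\Gamma$ times a family of blocks with independent standard Gaussian entries. It remains to bound
\[
\E\sup_{b,b'}\sum_{i=1}^{4n}\mathsf g_i\ip{\xi_i}b\ip{\xi'_i}{b'},
\]
where the $\mathsf g_i$ are standard Gaussians. The $\xi_i$ are real columns of $X'$ and the $\xi'_i$ are real rows of $X''$, each used twice. Apply \eqref{eq:RV} to the concatenated vectors $(\xi_i,\xi'_i)\in\R^{4n}$, with sparsity $4n_0$. Their entries are $\prec n^{-1/2}$, and the sum of their outer products is bounded. This gives the claim.
\end{proof}

\paragraph{The bound in $\ell_1$.}
Let $\Pi$ be the orthogonal projection onto the range of $\Ac$. Let $\omega>0$ be the parameter of $\lambda=0$, and let $\varepsilon$ be small in terms of $\omega$. Choose a polynomial $\pi$ with $|\pi(t)+1/t|\le\varepsilon$ on $[-3,-c_1]$. Then $\norm{\Pi-\Ac\,\pi(M)\Ac^*}\le3\varepsilon$.

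Let $b\in\R^{3n}$ be a unit vector with at most $n_0$ nonzero coordinates, and put $\tilde b_\ell=(b_{\ell a}\tilde z_{\ell a})_a$. Then
\[
\ip b{\Ac\,\pi(M)\Ac^*b}=\sum_{\ell,m}\ip{\tilde b_\ell}{U_\ell\,\pi(M)U_m^*\tilde b_m}.
\]
Insert the centered expansion of $\pi(M)$. A first letter of type $\ell$, or a last letter of type $m$, acts diagonally on $\tilde b_\ell$ or $\tilde b_m$ and does not enlarge its support. After removing such letters, Lemma~\ref{lem:sparse} applies to every term, unless $\ell=m$ and the word is empty or a single letter of type $\ell$.

Take $n_0=\lfloor n(\log n)^{-C}\rfloor$ with $C$ large. By Markov's inequality, with probability $1-o(1)$, the terms covered by the lemma add up to at most $\varepsilon$, for all such $b$ at once.

The other terms add up to $\sum_\ell\ip{\tilde b_\ell}{\diag(\pi_\ell(\T(z_\ell)))\tilde b_\ell}$, where $\pi_\ell(\tf_\ell)=\tau[\pi(\mf)\,|\,\tf_\ell]$. Conditional expectation is a contraction, so \eqref{eq:subord} gives $|\pi_\ell(t)-1/(\omega-t)|\le\varepsilon$ on $[-1,0]$. Since $\T(z)\tilde z=-|\tilde z|^2\tilde z$ and $|\tilde z|\le1$, we conclude that
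\[
\ip b{\Pi b}\le\sum_{\ell,a}b_{\ell a}^2\frac{|\tilde z_{\ell a}|^2}{\omega+|\tilde z_{\ell a}|^2}+5\varepsilon\le\frac1{1+\omega}+5\varepsilon\le1-c_2
\]
for a constant $c_2>0$.

It follows that no vector in the range of $\Ac$ has more than a fraction $1-c_2$ of its squared norm on $n_0$ coordinates. Let $S$ index the $n_0$ largest entries of $\Ac h$. The other entries are at most $\norm{\Ac h}_1/n_0$ in modulus, so
\[
c_2\norm{\Ac h}^2\le\norm{(\Ac h)_{S^c}}^2\le\norm{\Ac h}_1^2/n_0 .
\]
By \eqref{eq:l2}, $\norm{\Ac h}_1\ge c\sqrt{n_0}\norm h$ whenever $\operatorname{Im}x^*h=0$. The sum in Proposition~\ref{prop:sharp} is at least $\norm{\Ac h}_1$, which completes the proof. \qed

\appendix
\section*{Appendix: Gaussian inequalities and free sums}

\paragraph{Concentration on the torus.}
Let $X$ be a Lipschitz function of independent uniform phases, with values in a finite-dimensional normed space. Let $\mathsf g$ be an independent standard Gaussian vector. For $p\ge1$,
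\begin{equation}\label{eq:pisier}
\big(\E\norm{X-\E X}^p\big)^{1/p}\le C\Big(\E\Big\lVert\sum_i\mathsf g_i\,\partial_iX\Big\rVert^p\Big)^{1/p},
\end{equation}
with $C$ absolute. For Gaussian inputs this is the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi}. To transfer it, write each phase as a $\sqrt{2\pi}$-Lipschitz function of a Gaussian. Then use comparison of covariances: the expectation of a convex function of a centered Gaussian vector increases with the covariance. For scalar $X$, the right side is at most $C\sqrt p\,(\E\norm{\nabla X}^p)^{1/p}$. Applied conditionally, this gives \eqref{eq:conc}.

\paragraph{Sparse quadratic forms.}
Let $\xi_1,\dots,\xi_m\in\R^m$, and let $\xi^S$ denote the restriction of $\xi$ to a set $S$ of coordinates. Rudelson and Vershynin \cite[Lemma 3.5]{RV} proved that
\begin{equation}\label{eq:RV}
\E\sup_{|S|\le r}\Big\lVert\sum_i\mathsf g_i\,\xi_i^S\otimes\xi_i^S\Big\rVert\le C\sqrt r\,(\log m)^3\max_i\norm{\xi_i}_\infty\Big\lVert\sum_i\xi_i\otimes\xi_i\Big\rVert^{1/2}.
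\end{equation}
Their statement is for random signs, with a factor at most $\log^2m$. The contraction principle gives the Gaussian form above.

\paragraph{The free sum.}
The two facts used in Section~\ref{sec:rmt} are instances of subordination for free convolution \cite{Bi}. Here is a direct derivation. Let $\lambda>\lambda_+$ have parameter $\omega$, and put $g=g(\omega)$. Let $h$ be the sum of all alternating words in the elements $N_\omega(\tf_\ell)$, including the empty word. By freeness these words are orthogonal. Those of length $j\ge1$ have total squared norm $3\cdot2^{j-1}\kappa(\omega)^j$, so the sum converges in $L^2(\tau)$.

Let $h_\ell$ be the sum of the words that do not start with type $\ell$. Then $h=(1+N_\omega(\tf_\ell))h_\ell$, so $h_\ell=g(\omega-\tf_\ell)h$. Since $\sum_\ell h_\ell=2h+1$, we get $g(\lambda-\mf)h=1$.

Thus the integral of $(\lambda-t)^{-2}$ against the law of $\mf$ is locally bounded for $\lambda\in(\lambda_+,\infty)$. This forces the law to vanish on that interval, and then $(\lambda-\mf)^{-1}=gh$. Conditional expectation on $\tf_\ell$ kills every alternating centered word, except the empty word and single letters of type $\ell$. Hence $\tau[gh\,|\,\tf_\ell]=g(1+N_\omega(\tf_\ell))=(\omega-\tf_\ell)^{-1}$, which is \eqref{eq:subord}.

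\end{document}
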